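# Spectral rigidity of connections up to the dimension of the base

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cekić and Lefeuvre proved that, on a closed negatively curved $(n+1)$-manifold with simple length spectrum, the Bochner spectrum determines orthogonal connections of rank at most $q(n)$, a number between $n/2$ and $n$. For generic metrics and $n\ne3$ we replace $q(n)$ by $n$. This bound is exactly optimal for the underlying Wilson loop problem, and optimal up to an additive constant for the spectrum. The examples showing this disprove two conjectures of Cekić and Lefeuvre. We also obtain rigidity in arbitrary rank under a condition on the holonomy algebra.

## 1. Introduction

Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension $d=n+1\ge3$. A *connection* $E$ is a Euclidean vector bundle over $M$ with an orthogonal connection, considered up to gauge equivalence $\cong$.

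Let $\mathbf S(E)$ be the spectrum of $\nabla^*\nabla$, with multiplicities. Let $\mathbf W(E)$ be the function $\gamma\mapsto\operatorname{tr}\operatorname{Hol}_\gamma$ on oriented primitive closed geodesics. If $g$ is negatively curved with simple length spectrum, then $\mathbf S(E)$ determines $\mathbf W(E)$, by the Duistermaat–Guillemin trace formula [CL1, §4].

A Hermitian connection is always isospectral to its complex conjugate. Spectral statements about Hermitian connections are therefore to be read as statements about the underlying real connections.

### Previous results

Let $q(n)$ be the least $r$ for which there is a nonconstant polynomial map $S^n\to S^r$. Let $\nu(n)$ be the largest power of two not exceeding $n$. Then $\nu(n)\le q(n)\le n$ by Wood's theorem [W]. Moreover $q(n)$ is even, and $q(n)=\nu(n)$ for $n\le47$ [CL1, §2].

In negative curvature, Cekić and Lefeuvre [CL1, Theorems 1.1, 1.3 and 4.5] proved the following.

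- $\mathbf W$ is injective in real rank $\le q(n)$ and in complex rank $\le q(n)/2$. Hence $\mathbf S$ is injective in real rank $\le q(n)$ when the length spectrum is simple.
- The frame flow of a connection with holonomy $\mathrm{SO}(r)$ is ergodic if $\binom r2\le q(n)$. For holonomy $\mathrm U(r)$ the condition is $r^2\le q(n)$.

They conjectured that $\mathbf S$ and $\mathbf W$ are injective in all ranks when $d$ is odd [CL1, Conjectures 1.2 and 4.1].

To my knowledge these rank bounds have not been improved. In arbitrary rank, injectivity is known near generic connections, and within the classes of flat connections, sums of line bundles, and connections of small curvature [CL2]. The line bundle case has been extended to magnetic Schrödinger operators on Anosov manifolds [DF]. Kuwabara's isospectral connections [Ku] use coverings, where the length spectrum is not simple.

### New results

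**Definition.** The metric $g$ is *transcendental* if, on some coordinate ball $B\subset M$, it is conformal to a metric $\tilde g$ with the following property: no nonzero polynomial with rational coefficients in the derivatives $\partial^\alpha\tilde g^{ij}$ ($i\le j$, $|\alpha|\ge0$) vanishes identically on a nonempty open subset of $B$.

For a fixed polynomial and a fixed open set, nonvanishing is an open dense condition in the $C^\infty$ topology. So transcendence, like simplicity of the length spectrum, is a residual condition. It involves only the conformal class of $g$ on one arbitrarily small ball.

**Theorem A.** *Let $g$ be negatively curved and transcendental, with $d\ne4$. Then $\mathbf W$ is injective on connections of rank at most $n=d-1$. If the length spectrum is simple, so is $\mathbf S$.*

For example, in dimensions $7$, $15$ and $31$ the bounds $4$, $8$ and $16$ become $6$, $14$ and $30$. No genericity is required of the connections. On oriented $4$-manifolds, the bound $q(3)=2$ is already optimal for $\mathbf W$ [CL1, Proposition 4.2].

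**Theorem B (optimality).** *Let $d\ge3$.*

1. *If $g$ is not flat, there are inequivalent connections on $TM$ with the same $\mathbf W$.*
2. *If $g$ is not Einstein, there are inequivalent connections of rank $d+7$ with the same $\mathbf S$.*

Thus both conjectures fail in every odd dimension $d\ge3$, even for real bundles.

Next we allow arbitrary rank. Put $d'=d-1$, except that $d'=d-2$ for $d=4,8$. Call a compact Lie algebra *small* if each of its simple ideals embeds in $\mathfrak{so}(d')$ or in $\mathfrak{su}(d-3)$. The centre and the number of simple ideals are unrestricted.

Let $\pi:SM\to M$ be the unit tangent bundle. A smooth section of $\pi^*E$ is *invariant* if it is parallel along the geodesic flow.

**Theorem C.** *Let $d\ge4$, let $g$ be negatively curved and transcendental, and let $E$ be a connection of any rank with small holonomy algebra.*

1. *If $E'$ is any connection with $\mathbf W(E')=\mathbf W(E)$, then $E'\cong E$. The same holds for Hermitian connections.*
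2. *Every invariant section of $\pi^*E$ is the pullback of a parallel section.*

*Moreover, the frame flow is ergodic for every connection with holonomy $\mathrm{SO}(r)$, $r\le d'$, or $\mathrm U(r)$, $r\le d-3$.*

The complex range thus grows from $q(n)/2$ to $n-2$, and the ergodicity range from order $\sqrt n$ to order $n$. Taking $E$ trivial shows that these metrics carry no nontrivial transparent connection of any rank, in contrast with surfaces [P].

The last theorem extends the results of [CL1] with no additional hypothesis on $g$. Call a connection *anisotropic* if each simple ideal of its holonomy algebra embeds in $\mathfrak{so}(\nu(n))$.

**Theorem D.** *Let $g$ be any negatively curved metric. Then $\mathbf W$ is injective on the class of connections each of whose irreducible summands is anisotropic or has rank at most $q(n)$. If the length spectrum is simple, so is $\mathbf S$. The frame flow is ergodic for holonomy $\mathrm{SO}(r)$, $r\le\nu(n)$, or $\mathrm U(r)$, $2r\le\nu(n)$.*

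I do not know whether Theorem A holds without transcendence, or whether $\mathbf S$ is injective in the ranks $d,\dots,d+6$. Transcendence cannot be dropped from Theorem C(2): the tautological section $v$ of $\pi^*TM$ on a complex hyperbolic manifold with $d\ge6$ is a counterexample.

**Method.** As in [CL1], the problem reduces to sections that are polynomial in the velocity. We restrict their leading terms to the quadric of complex null directions. The main step, Proposition 3.1, shows that for a transcendental metric these leading terms degenerate at only finitely many points of the quadric, whatever the connection. Topological obstructions then give the rank bounds.

## 2. Invariant sections

In this section $g$ is negatively curved, so continuous invariant functions on $SM$ are constant. We use four known results.

**(F1)** [CL2, Theorem 1.3] If two Hermitian connections satisfy $\mathbf W(E')=\mathbf W(E)$, then there is an invariant unitary isomorphism $p:\pi^*E'\to\pi^*E$.

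The Euclidean version follows. Complexify, write $p=p'+ip''$, and choose $\tau\in\mathbb R$ such that $p'+\tau p''$ is invertible at one point. The modulus of its determinant is invariant, hence constant. Its polar part is then an invariant orthogonal isomorphism.

**(F2)** [GPSU, Theorem 1.3] Every invariant section is a finite sum $u=u_0+\dots+u_k$, where $u_j$ is fibrewise a harmonic homogeneous polynomial of degree $j$.

If $u_k\not\equiv0$, we call $k$ the *degree* and $u_k$ the *leading term*. Invariant sections of degree zero are pullbacks of parallel sections.

**(F3)** [GPSU, Theorem 1.4] A trace-free twisted conformal Killing tensor that vanishes over a hypersurface is zero. In particular, a leading term cannot vanish over a nonempty open subset of $M$.

**(F4)** Suppose that a connection has holonomy $G=\mathrm{SO}(r)$ or $\mathrm U(r)$ and that its frame flow is not ergodic. Then some associated vector bundle has an invariant section of positive degree.

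Indeed, Brin's transitivity group is then a proper closed subgroup of $G$. By Peter–Weyl, it fixes a nonzero vector in a nontrivial irreducible representation of $G$. This vector extends to an invariant section [CL1, Theorems 3.2 and 3.3], which cannot be parallel.

Identify $TM$ with $T^*M$. In coordinates, put
$$H=\tfrac12\sum g^{ij}(x)\xi_i\xi_j,\qquad X=\sum_i\big(H_{\xi_i}\partial_{x_i}-H_{x_i}\partial_{\xi_i}\big),$$
and let
$$Q_x=\{[\xi]\in\mathbb{CP}^{d-1}:H(x,\xi)=0\}.$$
This is a smooth irreducible quadric of dimension $d-2$. In a local trivialization, invariance reads $(X+A)u=0$ on $\{2H=1\}$, where the connection matrix $A(x,\xi)$ is linear in $\xi$.

A polynomial vanishing on the sphere is divisible by $2H-1$, so its top homogeneous part is divisible by $H$. Therefore a leading term $f$ satisfies
$$Xf+Af=Hf' \tag{1}$$
for some $f'$ that is smooth in $x$ and polynomial in $\xi$. For the same reason, if $p^Tp=1$ and $p$ has positive degree, its leading term satisfies
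$$f^Tf=0\quad\text{on }Q_x. \tag{2}$$
Thus the image of $f(x,\xi)$ is isotropic for the complex bilinear extension of the metric.

Finally, a nonzero harmonic polynomial is not divisible by $H$, so it does not vanish identically on $Q_x$.

## 3. Zeros on the null quadric

Let $g$ be transcendental and let $B$ be the ball in the definition. Multiplying $H$ by a positive function of $x$ preserves the form of (1) and multiplies $A$ by that function. So in this section we may assume $g=\tilde g$.

**Proposition 3.1.** *Let $f(x,\cdot):\mathbb C^d\to\mathbb C^N$, $x\in B$, be a smooth family of homogeneous polynomial maps of degree $k$. Suppose it satisfies (1) for some smooth complex matrix $A$ that is linear in $\xi$. Then, for $x$ in a residual subset of $B$, the set*
$$Y_x=\{[\xi]\in Q_x:f(x,\xi)=0\}$$
*is finite or equal to $Q_x$.*

The generic nonexistence of untwisted Killing tensors is due to Kruglikov and Matveev [KM]. Here $A$ is an additional unknown. We eliminate it by passing to the ideal of $Y_x$.

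*Proof.* Let $\mathcal P^l$ be the space of complex forms of degree $l$ in $\xi$. Let $I_x$ be the ideal generated by $H(x,\cdot)$ and the components of $f(x,\cdot)$, and let $J_x=\sqrt{I_x}$. Write $I_x^l,J_x^l\subset\mathcal P^l$ for their graded pieces.

*Step 1: the radical is invariant.* The spaces $I^l_x$ and $J^l_x$ depend semialgebraically on the coefficients of $H(x,\cdot)$ and $f(x,\cdot)$. A semialgebraic map is smooth on each piece of some finite partition into submanifolds. The preimages in $B$ of these pieces are locally closed, so their interiors have dense union. Hence $I^l$ and $J^l$ are smooth subbundles, of locally constant rank, over an open dense set $B_l\subset B$.

Let $u$ be a smooth local section of $J^l$ over $B_l$. By the effective Nullstellensatz, $u(x)^e\in I_x$ for an exponent $e$ independent of $x$. Locally on $B_l\cap B_{le}$, the form $u^e$ is therefore a combination of $H$ and the components of $f$, with coefficients smooth in $x$ and polynomial in $\xi$.

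By (1) and $XH=0$, the derivation $X$ preserves such combinations. Since
$$X^e(u^e)\equiv e!\,(Xu)^e\pmod u,$$
we get $Xu\in J^{l+1}$ on $B_l\cap B_{le}$. By continuity, this holds on $B_l\cap B_{l+1}$.

*Step 2: a differential system.* Consider the points of $\bigcap_lB_l$ at which the Taylor coefficients of the $g^{ij}$, $i\le j$, are algebraically independent over $\mathbb Q$. They form a residual set. Take one of them as the origin, and suppose for a contradiction that $Y=Y_0$ is infinite and different from $Q_0$.

Choose $l$ such that $J_0$ is generated in degrees at most $l$. Choose a complement $C$ of $J_0^l$ in $\mathcal P^l$. Near $0$ there is a frame $(u_\mu)$ of $J^l$ with $u_\mu(x)-u_\mu(0)\in C$. Among the products $\xi_iu_\mu$, select a family $(w_\rho)$ that is a basis of $J_0^{l+1}$ at $x=0$. It is a frame of $J^{l+1}$ near $0$. By Step 1 there are smooth functions $c_{\mu\rho}(x)$ with
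$$Xu_\mu+\sum_\rho c_{\mu\rho}w_\rho=0. \tag{3}$$

Let a superscript $(j)$ denote the homogeneous Taylor term of degree $j$ in $x$. For $j\ge1$, the part of (3) of degree $j-1$ has the form
$$\mathcal L(\partial_x)\big(H^{(j)},u^{(j)},c^{(j-1)}\big)=R_j. \tag{4}$$
The coefficients of $R_j$ are polynomials over $\mathbb Q$ in those of $H^{(i)},u^{(i)},c^{(i-1)}$ with $i<j$. The constant coefficient operator $\mathcal L(\partial_x)$ has symbol
$$\mathcal L(\zeta)(h,\phi,c)_\mu=\langle\xi,\zeta\rangle\phi_\mu-h\,D_\zeta u_\mu^{(0)}+\sum_\rho c_{\mu\rho}w_\rho^{(0)}.$$
Here $h\in\mathcal P^2$, $\phi_\mu\in C$, $c_{\mu\rho}\in\mathbb C$, $D_\zeta=\sum\zeta_i\partial_{\xi_i}$, and $\langle\xi,\zeta\rangle=\sum g^{ij}(0)\xi_i\zeta_j$.

*Step 3: there are $\zeta\in\mathbb C^d$ and $0\ne h_0\in\mathcal P^2$ such that $\mathcal L(\zeta)$ is injective on triples with $h\in\mathbb Ch_0$.*

Choose a smooth point $[\xi_0]$ of $Y$ on a component of positive dimension. The tangent space $T$ at $\xi_0$ of the cone over $Y$ is a proper subspace of $\xi_0^\perp$, because $Y\ne Q_0$. Every component of $Y$ contains a point other than $[\xi_0]$. So a general $\zeta\in\xi_0^\perp$ has two properties:

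- $\zeta\notin T$;
- the linear form $\langle\cdot,\zeta\rangle$ vanishes identically on no component of $Y$.

Since $J_0$ is radical and generated in degrees at most $l$, the first property gives $D_\zeta u_\mu^{(0)}(\xi_0)\ne0$ for some $\mu$. Choose $h_0$ with $h_0(\xi_0)\neq0$.

Suppose $\mathcal L(\zeta)(\tau h_0,\phi,c)=0$. Evaluating at $\xi_0$ gives $\tau=0$. Then $\langle\xi,\zeta\rangle\phi_\mu$ vanishes on $Y$, so the second property gives $\phi_\mu\in J_0^l\cap C=0$. Finally $c=0$, because the $w_\rho^{(0)}$ are independent.

*Step 4: counting Taylor coefficients.* Put $D=\dim\mathcal P^2$ and $m_j=\binom{j+d-1}{d-1}$. Let $Z_j$ be the solution space of the homogeneous equation associated with (4). The solutions whose $h$-component takes values in $\mathbb Ch_0$ form a subspace of codimension at most $(D-1)m_j$.

By Step 3, the symbol restricted to $h\in\mathbb Ch_0$ has a maximal minor $\delta(\zeta)\not\equiv0$. This minor is homogeneous because each column is. By Cramer's rule, $\delta(\partial_x)$ kills every scalar component of a solution in the subspace.

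The operator $\delta(\partial_x)$ maps forms of degree $j$ onto forms of degree $j-\deg\delta$, being dual to multiplication by $\delta$. Its kernel in degree $j$ thus has dimension $O(j^{d-2})$. Hence
$$\dim Z_j\le(D-1)m_j+O(j^{d-2}).$$

Let $K_0\subset\mathbb C$ be the field generated by the coefficients of $H^{(0)}$, of $u^{(0)}$, and of a basis of $C$. Obtain $K_j$ from $K_{j-1}$ by adjoining the coefficients of $H^{(j)},u^{(j)},c^{(j-1)}$. These solve the linear system (4), which is defined over $K_{j-1}$. So $\operatorname{trdeg}(K_j/K_{j-1})\le\dim Z_j$.

The Taylor coefficients of $H$ are algebraically independent, and therefore
$$D\binom{j+d}{d}\le\operatorname{trdeg}_{\mathbb Q}K_j\le(D-1)\binom{j+d}{d}+O(j^{d-1}).$$
This is false for large $j$. ∎

**Corollary 3.2.** *Suppose also that $A$ takes values in the Lie algebra of an algebraic group $\Gamma\subset\mathrm{GL}_N(\mathbb C)$. Partition $\mathbb C^N$ into finitely many $\Gamma$-invariant, Zariski locally closed cones. Then, for residual $x\in B$, one of these cones contains $f(x,\xi)$ for all but finitely many $[\xi]\in Q_x$.*

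*Proof.* Let $Z$ be a closed invariant cone. For large $l$, it is the zero set of a basis $\Psi=(\Psi_1,\Psi_2,\dots)$ of the forms of degree $l$ vanishing on $Z$. The span of these forms is $\Gamma$-invariant. By the chain rule, $\Psi\circ f$ therefore satisfies an equation of the form (1).

For residual $x$, the preimage of $Z$ in $Q_x$ is thus finite or all of $Q_x$. Each piece of the partition is a difference of two closed invariant cones, and the claim follows. ∎

## 4. Maps from a punctured quadric

Let $d\ge4$, let $m=d-2$, and let $Q=\{\sum\xi_i^2=0\}\subset\mathbb{CP}^{d-1}$, with hyperplane class $\eta$. Let $Q^\circ$ be the complement in $Q$ of a finite set invariant under complex conjugation.

The first lemma adapts a Chern class argument of Tango [T].

**Lemma 4.1.** *If $r\le d-3$, every morphism from $Q^\circ$ to a Grassmannian of subspaces of $\mathbb C^r$ is constant.*

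*Proof.* We may assume $r\ge2$, so $m\ge3$. The rational cohomology of $Q^\circ$ agrees with that of $Q$ in degrees at most $2m-2$. The latter is spanned by the powers of $\eta$ and, for even $m$, a middle class annihilated by $\eta$. Killing that class gives a graded ring homomorphism
$$H^{\rm even}(Q^\circ;\mathbb Q)\to\mathbb Q[\eta]/(\eta^m),$$
which is injective in degree two.

Let $S$ be the pullback of the tautological bundle. The identity $c(S)c(\mathbb C^r/S)=1$ maps to an identity between polynomials in $\eta$ of degree at most $r<m$. It therefore holds in $\mathbb Q[\eta]$, and so $c_1(S)=0$. The morphism is thus constant on every complete irreducible curve in $Q^\circ$. Two general points lie on a conic contained in $Q^\circ$. ∎

The next lemma uses a method familiar from the study of spaces of matrices of constant rank [LY].

**Lemma 4.2.** *Let $S$ be a continuous map from $Q^\circ$ to the isotropic $s$-planes of $\mathbb C^r$, with $s\ge1$ and $S(\bar\xi)=\overline{S(\xi)}$. If $r\le d-1$, then*
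$$(d,r,s)\in\{(4,3,1),\ (7,6,2),\ (8,7,3)\}.$$

*Proof.* Points of $Q$ correspond to oriented real $2$-planes. Choose a unit vector $v$ lying in none of the finitely many deleted planes. Then $u\mapsto[v+iu]$ maps the unit sphere $S^m\subset v^\perp$ into $Q^\circ$. We obtain a family with $S(-u)=\overline{S(u)}$.

Isotropy gives $S\cap\bar S=0$. The real points of $S\oplus\bar S$ therefore form a rank $2s$ subbundle $P$ of the trivial bundle $\mathbb R^r$ over $\mathbb{RP}^m$. The complex structure $\mathcal J(u)$ on $P$ with $i$-eigenspace $S(u)$ is odd in $u$. Hence $P\otimes L\cong P$, where $L$ is the tautological line bundle.

By Adams [A], $\widetilde{KO}(\mathbb{RP}^m)$ is cyclic of order $2^{\varphi}$ and generated by $L-1$. Here $\varphi$ is the number of integers in $[1,m]$ congruent to $0,1,2$ or $4$ modulo $8$. Write $P=2s+a(L-1)$. Then $P\otimes L=2s+(2s-a)(L-1)$, so
$$a\equiv s\pmod{2^{\varphi-1}},\qquad w(P)=(1+z)^a\in\mathbb F_2[z]/(z^{m+1}).$$

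We cannot have $w(P)=(1+z)^s$. Indeed, $w(P^\perp)$ has degree at most $r-2s$. The product $w(P)w(P^\perp)$ would then be a nonconstant polynomial of degree at most $r-s\le m$, whereas it equals $1$.

Put $\nu=\nu(m)$, so that $(1+z)^{2\nu}=1$. The number $2^{\varphi-1}$ is a multiple of $2\nu$ for $m\ge9$, and equals $\nu$ for $m\le8$. It follows that $m\le8$ and $w(P)=(1+z)^{\nu+s}$.

We have $2s\le r\le m+1\le2\nu$. If $s=\nu$, then $P=\mathbb R^{m+1}$ and $u\mapsto\mathcal J(u)e_1$ is an odd map $S^m\to S^{m-1}$, contradicting Borsuk–Ulam. So $s<\nu$.

Now $w(P^\perp)=(1+z)^{\nu-s}$ gives $\nu+s\le r$. Also $\nu+s>m$, since otherwise $w_{\nu+s}(P)\ne0$ in a degree above the rank of $P$. Thus $\nu+s=r=m+1$. The possible pairs $(r,s)$ are
$$(3,1),\ (5,1),\ (6,2),\ (7,3),\ (9,1).$$
For $(5,1)$ and $(9,1)$ we would have $w_{r-1}(P)\neq0$, although $P$ has rank two. ∎

We now recall the theory of instability. Let $G$ be a compact connected Lie group with Lie algebra $\mathfrak g$, and let $V$ be a real representation. A nonzero $v\in V_{\mathbb C}$ is *unstable* if all homogeneous $G$-invariant polynomials of positive degree vanish at $v$.

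Identify a cocharacter of $G_{\mathbb C}$ with its derivative $\theta\in\mathfrak g_{\mathbb C}$, which is conjugate to an element of $i\mathfrak g$. Measure lengths of cocharacters by the trace form of a faithful real representation.

**(K1)** (Kempf [Ke, §3].) An unstable $v$ determines a nonempty set $\Lambda(v)$ of optimal indivisible cocharacters. This set is a single conjugacy class under the parabolic subgroup that its elements define. It depends only on the line $[v]$, and $\Lambda(\bar v)=\overline{\Lambda(v)}$.

**(K2)** (Hesselink [H]; see also [Ki, §§12–13].) The unstable vectors are partitioned into finitely many invariant locally closed cones, called strata. For each stratum there is a cocharacter $\theta_0\neq0$, with parabolic $P_0$, such that $\Lambda(v)=\operatorname{Ad}(g_vP_0)\theta_0$ on the stratum. The map $v\mapsto g_vP_0$ is a morphism from the stratum to $G_{\mathbb C}/P_0$.

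**(K3)** (Kempf [Ke, §4].) If an unstable vector is defined over a field $K\supset\mathbb R$, it is driven to zero by a cocharacter defined over $K$.

**Lemma 4.3.** *If $\mathfrak g$ is small, no morphism $Q^\circ\to\mathbb P(V_{\mathbb C})$ commuting with conjugation has its image in a single unstable stratum.*

*Proof.* Suppose that $\xi\mapsto[v(\xi)]$ is such a morphism. The elements $\theta\in\Lambda(v(\xi))$, for all $\xi$, are mutually conjugate. They therefore have a common central component, which lies in $i\mathfrak g$. This component is also real, since $\bar\theta$ occurs at $\bar\xi$. So it is zero.

Hence the $\theta$ have nonzero components in the complexification of some fixed simple ideal. Let $\mathfrak g$ act on $\mathbb C^r$ through an embedding of that ideal in $\mathfrak{su}(d-3)$ or $\mathfrak{so}(d')$.

Then $\theta$ acts as a nonzero diagonalizable operator with real eigenvalues and trace zero. Let $S(\xi)\ne0$ be the sum of its positive eigenspaces. This space is stable under the parabolic subalgebra of $\theta$. By (K1) and (K2), it is independent of the choice of $\theta\in\Lambda(v(\xi))$ and defines a morphism from $Q^\circ$ to a Grassmannian.

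In the unitary case, $\bar\theta$ acts as $-\theta^*$. So $S(\bar\xi)$ is Hermitian orthogonal to $S(\xi)$. But $S$ is constant by Lemma 4.1, a contradiction.

In the orthogonal case, $S(\xi)$ is isotropic and $S(\bar\xi)=\overline{S(\xi)}$. By Lemma 4.2 and the definition of $d'$, we must have $d=7$. But then $\mathfrak{so}(d')=\mathfrak{so}(6)\cong\mathfrak{su}(4)=\mathfrak{su}(d-3)$, and the unitary case applies. ∎

## 5. Proofs of Theorems A and C

**Proposition 5.1.** *Assume the hypotheses of Theorem C, and let $E'$ be any connection. Let $f$ be the leading term of a nonzero invariant section of $\pi^*\operatorname{Hom}(E',E)$. Then there are a point $x$ and a nonzero subspace $S=\bar S\subset E_x\otimes\mathbb C$ such that $\operatorname{im}f(x,\xi)=S$ for all but finitely many $[\xi]\in Q_x$.*

*Proof.* Let $G$ be the closure of the restricted holonomy group of $E$. Taking the closure does not change the derived Lie algebra, so $\mathfrak g$ is small. Trivialize $E$ and $E'$ over $B$ by radial parallel transport, with fibres $\mathbb R^r$ and $\mathbb R^{r'}$. Then $f$ satisfies (1), with $A$ taking values in the Lie algebra of the image of $G_{\mathbb C}\times\mathrm{GL}_{r'}(\mathbb C)$.

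For each $s\ge1$, choose homogeneous generators $\psi_1,\psi_2,\dots$ of positive degree for the $G$-invariant polynomials on $\Lambda^s\mathbb C^r$. Partition $\mathbb P(\Lambda^s\mathbb C^r)$ into the unstable strata and the affine varieties
$$\{\psi_1=\dots=\psi_{i-1}=0,\ \psi_i\ne0\}.$$
Then partition $\operatorname{Hom}(\mathbb C^{r'},\mathbb C^r)$ by the rank $s$ and by the piece containing the Plücker point of the image.

By Corollary 3.2 and (F3), there is a point $x\in B$ at which $f(x,\cdot)$ maps some $Q^\circ\subset Q_x$ into one piece of rank $s\ge1$. The Plücker map $Q^\circ\to\mathbb P(\Lambda^s\mathbb C^r)$ commutes with conjugation, since $f$ is real. By Lemma 4.3, it takes values in one of the affine pieces. It is therefore constant, because $\dim Q\ge2$ and regular functions on $Q^\circ$ extend to $Q$. ∎

**Proof of Theorem C.** (1) Take $p:\pi^*E'\to\pi^*E$ from (F1). In the Hermitian case, regard it as a real orthogonal map. If $p$ had positive degree, the space $S$ of Proposition 5.1 would be isotropic, by equation (2). This is impossible for $0\ne S=\bar S$. So $p$ is parallel, and $E'\cong E$.

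(2) Apply Proposition 5.1 with $E'$ trivial of rank one. On the null cone at $x$ we get $f=\chi f_0$, where $f_0$ is a fixed vector and $\chi$ is a scalar form with finitely many zeros on $Q_x$. Since $\dim Q_x\ge2$, the degree is zero.

Ergodicity follows from part (2) and (F4), since quotients of a small Lie algebra are small. ∎

**Proof of Theorem A.** The case $d=3$ is contained in Theorem D, proved independently below. For $d\ge5$, Theorem C covers everything except rank $7$ in dimension $8$.

In that case, suppose that the map $p$ from (F1) has degree $k\ge1$ and leading term $f$. By Corollary 3.2 and (F3), at some $x$ the matrix $f(x,\xi)$ has constant rank $s\ge1$ on some $Q^\circ$.

The bundles $S_1=\operatorname{im}f$ and $S_2=\operatorname{im}f^T$ are isotropic, by (2) applied to $p$ and $p^T$. Lemma 4.2 gives $s=3$. Since $\ker f=S_2^\perp$, the map $f$ induces an isomorphism
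$$S_2^*\cong S_1\otimes\mathcal O(k).$$

Restrict to a smooth hyperplane section contained in $Q^\circ$. Its rational cohomology is $\mathbb Q[\eta]/(\eta^6)$. The trivial bundle $\mathbb C^7$ has a filtration with quotients $S_i$, a self-dual line bundle, and $S_i^*$. Hence $\operatorname{ch}_2(S_i)=\operatorname{ch}_4(S_i)=0$.

Write the Chern roots of $S_1$ as $\frac k2(z_a-1)\eta$, with $z_1,z_2,z_3\in\mathbb C$. Those of $S_2^*$ are then $\frac k2(z_a+1)\eta$. So, for both signs,
$$\sum_a(z_a\pm1)^2=\sum_a(z_a\pm1)^4=0.$$
The quadratic equations give $\sum z_a=0$ and $\sum z_a^2=-3$. For three numbers with sum zero, $\sum z_a^4=\frac12(\sum z_a^2)^2=\frac92$. Averaging the two quartic equations now gives $\frac92-18+3=0$, which is false. So $p$ is parallel.

The statement about $\mathbf S$ follows from the trace formula. ∎

## 6. Proof of Theorem D

**Lemma 6.1.** *For any negatively curved metric, every invariant section of an anisotropic connection has degree zero.*

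*Proof.* Suppose that $u$ is invariant, of positive degree, with leading term $f$. Choose $x$ with $f(x,\cdot)\ne0$. Let $\hat G$ be the closure of the holonomy group at $x$, and let $G$ be its identity component.

If $\psi$ is a homogeneous $\hat G$-invariant polynomial of positive degree, then $\psi(u)$ is an invariant function, hence constant. Taking top homogeneous parts gives $\psi(f)=0$ on $Q_x$.

Let $K$ be the fraction field of $\mathbb R[\xi]/(\xi_1^2+\dots+\xi_d^2)$. Since $\hat G/G$ is finite, $f(x,\cdot)$ is a $G$-unstable vector defined over $K$. By (K3) there is a nonzero cocharacter $\theta\in\mathfrak g\otimes K$.

The central component of $\theta$ lies in $i\mathfrak g$. It therefore vanishes, because the cone is geometrically irreducible and so $i\notin K$. Hence $\theta$ acts nontrivially on $K^{\nu(n)}$ through the embedding of some simple ideal in $\mathfrak{so}(\nu(n))$. This action is diagonalizable with rational eigenvalues. An eigenvector with nonzero eigenvalue is isotropic.

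Thus $-1$ is a sum of fewer than $\nu(n)$ squares in $K$. This contradicts Pfister's theorem that $K$ has level $\nu(n)$ [L, Chapter XI, §2]. ∎

The ergodicity assertion follows from Lemma 6.1 and (F4).

Now let $F$ be irreducible, and either anisotropic or of rank at most $q(n)$. An invariant symmetric endomorphism of $\pi^*F$ has constant eigenvalues, so its spectral projections $\Pi$ are smooth and invariant. The orthogonal map $1-2\Pi$ has degree zero. In the anisotropic case this is Lemma 6.1. In the other case, its columns are polynomial maps from $S^n$ to a sphere of dimension less than $q(n)$. By irreducibility, the endomorphism is a constant scalar.

Finally, take $p$ from (F1), and let $p_0:\pi^*F'\to\pi^*F$ be a nonzero block between irreducible summands. Then $p_0^Tp_0$ and $p_0p_0^T$ are scalars, so $p_0$ is a constant multiple of an orthogonal isomorphism.

If the common rank is at most $q(n)$, then $p_0$ has degree zero, as above. Otherwise $F$ and $F'$ are both anisotropic. Then so is $\operatorname{Hom}(F',F)$, whose holonomy algebra is a quotient of a subalgebra of the sum of theirs, and Lemma 6.1 applies. Thus $p$ is parallel. The statement about $\mathbf S$ again follows from the trace formula. ∎

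## 7. Proof of Theorem B

Identify $2$-forms with skew endomorphisms by $b(u,v)=\langle bu,v\rangle$, and put $u\wedge v=vu^T-uv^T$. Give skew endomorphisms the inner product $\frac12\operatorname{tr}(A^TB)$, so that $\langle A,u\wedge v\rangle=\langle Au,v\rangle$.

Let $\nabla$ be the Levi-Civita connection and $R$ its curvature. For an endomorphism field $\beta$, put $\operatorname{div}\beta=\sum_i(\nabla_{e_i}\beta)e_i$. On $2$-forms, this is minus the codifferential.

### 7.1. Equal Wilson loops in rank $d$

For a vector field $Y$, consider the orthogonal connections with vectorial torsion
$$\nabla^\pm_u=\nabla_u\pm u\wedge Y.$$
Along a unit speed geodesic with velocity $v$, the reflection $p=1-2vv^T$ is $\nabla$-parallel, and
$$p(v\wedge Y)p^{-1}=pv\wedge pY=-v\wedge Y.$$
So $p$ intertwines the two parallel transports, and $\mathbf W(\nabla^+)=\mathbf W(\nabla^-)$.

Choose a tangent plane $u\wedge v$ of nonzero sectional curvature, at a point $x$. Choose $Y$ with $Y(x)=0$ and $\nabla Y(x)=\mathrm{Id}$. The curvatures at $x$ are $R(u,v)\mp2u\wedge v$. These have different norms, so the connections are inequivalent. This proves part (1).

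### 7.2. Two-forms with a prescribed square

For a tuple $b=(b_\alpha)$ of skew endomorphisms of $V=\mathbb R^d$, put $\Theta(b)=\sum_\alpha b_\alpha^Tb_\alpha$.

**Lemma 7.1.** *Let $T$ be a symmetric endomorphism field on $M$. For large constants $c$, there are a connection $N$ of rank at most $6$ and an $N$-valued $2$-form $b$ such that*
$$\Theta(b)=c\,\mathrm{Id}+T,\qquad\operatorname{div}b=0.$$
*The divergence is taken using the connection on $N$.*

*Proof.* Call a tuple *good* if it satisfies the following two conditions.

(a) If vectors $y_\alpha\in V$ satisfy $b_\alpha y_\beta=b_\beta y_\alpha$ for all $\alpha,\beta$, then they all vanish.

(b) There are no subspaces $0\ne U_1\subset U_2$ with $\dim U_1+\dim U_2=d$ and $b_\alpha(U_1,U_2)=0$ for all $\alpha$.

Both conditions are invariant under $b\mapsto P^TbP$ for $P\in\mathrm{GL}(V)$, and under changes of basis in the index $\alpha$.

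*Step 1: there is an everywhere good form.* For $d=3,4$, take $N=\Lambda^2TM$ and the tautological tuple $b_{ij}=e_i\wedge e_j$. Condition (b) is clear. For (a), the equations $b_{ij}y_{ik}=b_{ik}y_{ij}$ with $i,j,k$ distinct give $(y_{ij})_i=0$ and $(y_{ij})_k=(y_{ik})_j$. Together with $y_{ij}=-y_{ji}$, these force $y=0$.

For $d\ge5$, take $N=M\times\mathbb R^6$. By transversality, it suffices to show that the semialgebraic set of bad tuples has codimension greater than $d$.

For (a), the tuples $y$ of rank $\rho$, up to scale, form a manifold of dimension $\rho(d+6-\rho)-1$. After a change of basis, $y_1,\dots,y_\rho$ are independent and the other $y_\alpha$ vanish. The equations then impose
$$(6-\rho)\Big(\rho d-\tbinom{\rho+1}2\Big)+\tbinom\rho2d$$
independent linear conditions on $b$. The first term counts the conditions $b_\alpha y_\beta=0$ for $\beta\le\rho<\alpha$. The second counts those with $\alpha<\beta\le\rho$. Their independence is clear in directions transverse to the span of the $y_\alpha$. On that span it is the usual isomorphism $\mathbb R^\rho\otimes\Lambda^2\mathbb R^\rho\to\Lambda^2\mathbb R^\rho\otimes\mathbb R^\rho$ given by skew-symmetrization.

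For $\rho=1,\dots,6$, the codimension is therefore at least
$$4d-9,\quad7d-19,\quad9d-26,\quad10d-27,\quad10d-19,\quad9d+1,$$
respectively. All of these exceed $d$.

For (b), put $s=\dim U_1\le d/2$. The flags form a manifold of dimension $s(2d-3s)$, and each flag imposes $3s(2d-3s-1)$ conditions. The codimension is at least $s(4d-6s-3)$, which exceeds $d$ for $d\ge5$.

*Step 2: normalization.* We use a convexity argument of Kempf–Ness type [KN]. Let $b$ be good. Let $\lambda\ne0$ be symmetric, with eigenvalues $\lambda_1\ge\dots\ge\lambda_d$ and eigenbasis $(e_i)$.

If $\operatorname{tr}\lambda\ge0$, then $\sum_{s<d}\lambda_s>0$. So $\lambda_s+\lambda_{d-s}>0$ for some $1\le s\le d/2$. By (b),
$$b(e_i,e_j)\ne0\quad\text{for some }i,j\text{ with }\lambda_i+\lambda_j>0. \tag{5}$$

On the symmetric space $\mathrm{GL}(V)/\mathrm O(V)$, consider
$$\Phi(P)=\tfrac14\operatorname{tr}\Theta(P^TbP)-\log|\det P|.$$
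With $b'=P^TbP$, its restriction to a geodesic is
$$\Phi(Pe^{\tau\lambda})=\tfrac14\sum_{i,j}|b'(e_i,e_j)|^2e^{2\tau(\lambda_i+\lambda_j)}-\tau\operatorname{tr}\lambda+\text{const}.$$
The second derivative is positive, by (5) applied to $b'$ and one of $\pm\lambda$. The function tends to $+\infty$ as $\tau\to+\infty$: use (5) if $\operatorname{tr}\lambda\ge0$, and the linear term otherwise.

So $\Phi$ has a unique minimum. It is nondegenerate, hence smooth in $b$, and the critical point equation is $\Theta(b')=\mathrm{Id}$. Represent the minimum by a positive symmetric $P$, at each point of $M$. This gives a smooth good form $b^0$ with $\Theta(b^0)=\mathrm{Id}$.

Now consider the map $P\mapsto\Theta(Pb^0P)$ on symmetric matrices. Its derivative $\dot\Theta$ at the identity, in a direction $\lambda\ne0$, satisfies
$$\operatorname{tr}(\lambda\dot\Theta)=\sum_{i,j}(\lambda_i+\lambda_j)^2|b^0(e_i,e_j)|^2>0.$$
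By the inverse function theorem and compactness, for large $c$ there is a smooth field $P$ near the identity with $\Theta(Pb^0P)=\mathrm{Id}+T/c$. Put $b=\sqrt c\,Pb^0P$. This form is good and has the required square.

*Step 3: the connection.* Start with any orthogonal connection on $N$. Changing it by a skew matrix of $1$-forms $C_{\alpha\beta}$ changes $\operatorname{div}b$ by $\big(\sum_\beta b_\beta C_{\alpha\beta}\big)_\alpha$.

A tuple $y$ is orthogonal to the image of this bundle map exactly when $b_\alpha y_\beta=b_\beta y_\alpha$ for all $\alpha,\beta$. By (a), the map is surjective. So a smooth choice of $C$ gives $\operatorname{div}b=0$. ∎

### 7.3. Isospectral connections

Since $g$ is not Einstein, Schur's lemma gives a point at which $\operatorname{Ric}$ is not scalar. Choose a coclosed $2$-form $\omega$ and a tangent vector $u_0$ at that point with
$$\operatorname{Ric}(\omega u_0,u_0)\ne0.$$
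This is possible because, for $d\ge3$, the codifferential of a $3$-form can take any prescribed value at a point.

Apply Lemma 7.1 with $T=\operatorname{Ric}-\omega^T\omega$. For $t\in\mathbb R$, put
$$\beta_0=t\,\mathrm{Id}+\omega,\qquad\beta_\alpha=b_\alpha\quad(\alpha\ge1).$$
For $w=(w_0,w_1,\dots)\in\mathbb R\oplus N$, put $a_uw=\sum_{\alpha\ge0}w_\alpha\beta_\alpha u$. On $TM\oplus(\mathbb R\oplus N)$, define
$$\nabla^t_u=\nabla_u^{\oplus}+\begin{pmatrix}0&a_u\\-a_u^T&0\end{pmatrix},$$
where $\nabla^\oplus$ is the direct sum connection. Write $E_t$ for this orthogonal connection.

**The connections $E_t$ and $E_{-t}$ are isospectral.** We have $\operatorname{div}\beta=0$ and
$$\sum_ia_{e_i}a_{e_i}^T=\sum_{\alpha\ge0}\beta_\alpha\beta_\alpha^T=(t^2+c)\mathrm{Id}+\operatorname{Ric}.$$
Let $\Delta_1=\nabla^*\nabla+\operatorname{Ric}$ be the Hodge Laplacian on vector fields. Expanding $-\sum_i(\nabla^t_{e_i})^2$ in a normal frame gives
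$$(\nabla^t)^*\nabla^t=\begin{pmatrix}\Delta_1+t^2+c&L_t\\L_t^*&\Delta_{\mathbb R\oplus N}+\big(\operatorname{tr}\beta_\alpha^T\beta_\gamma\big)_{\alpha,\gamma}\end{pmatrix},$$
where
$$L_tw=-2t\operatorname{grad}w_0-2\operatorname{div}\Big(w_0\omega+\sum_{\alpha\ge1}w_\alpha b_\alpha\Big).$$

The diagonal blocks are even in $t$, because $\omega$ and the $b_\alpha$ are trace-free. The first term of $L_tw$ is exact and the second is coexact.

Let $U$ be the orthogonal involution of $L^2(TM)$ equal to $-1$ on gradients and $+1$ on their orthogonal complement. It commutes with $\Delta_1$, and $UL_t=L_{-t}$. So $U\oplus1$ conjugates the Laplacian of $E_t$ to that of $E_{-t}$.

**They are inequivalent for $t\ne0$.** Let $F^t$ be the curvature of $E_t$. Put $\sigma=u\wedge v$ and $\dot\sigma=\omega u\wedge v+u\wedge\omega v$. Define a symmetric operator on $\Lambda^2TM$ by
$$\mathcal R(u\wedge v)=R(u,v)+\omega u\wedge\omega v+\sum_{\alpha\ge1}b_\alpha u\wedge b_\alpha v.$$
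The only parts of $F^t(u,v)$ that depend on $t$ are:

- the $TM$ block, which equals $t^2\sigma+t\dot\sigma+\mathcal R\sigma$;
- the entries $(0,\alpha)$ and $(\alpha,0)$ of the $\mathbb R\oplus N$ block, which equal $\pm\big(2t\,b_\alpha(\sigma)+b_\alpha(\dot\sigma)\big)$.

Since $\langle\sigma,\dot\sigma\rangle=0$, we obtain
$$|F^t(u,v)|^2-|F^{-t}(u,v)|^2=2t\,\frac{d}{d\tau}\Big|_{\tau=0}\kappa(e^{\tau\omega}u,e^{\tau\omega}v),$$
where
$$\kappa(u,v)=\langle\mathcal R\sigma,\sigma\rangle+2\sum_{\alpha\ge1} b_\alpha(\sigma)^2=\langle R(u,v)u,v\rangle+\omega(u,v)^2+3\sum_{\alpha\ge1} b_\alpha(u,v)^2.$$
By the choice of $b$, for any orthonormal basis $(e_i)$,
$$\sum_i\kappa(u,e_i)=2\operatorname{Ric}(u,u)+3c|u|^2-2|\omega u|^2.$$
The last two terms are invariant under $e^{\tau\omega}$. Hence
$$\sum_i\Big(|F^t(u_0,e_i)|^2-|F^{-t}(u_0,e_i)|^2\Big)=8t\operatorname{Ric}(\omega u_0,u_0)\ne0.$$

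These curvature norms are gauge invariant, so $E_t\not\cong E_{-t}$. The rank is at most $d+7$. Adding trivial summands preserves both isospectrality and the curvature norms. This proves part (2). ∎
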